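# The archimedean Ichino–Ikeda integral for discrete series of $U(p,q)\supset U(p-1,q)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ and $\sigma$ be discrete series, or limits of discrete series, of $U(p,q)$ and $U(p-1,q)$. For every signature and every pair satisfying the Gan–Gross–Prasad condition, we construct a vector in $\pi\otimes\sigma^\vee$ from a product of determinants and compute its local Ichino–Ikeda integral exactly. The value is the ratio of archimedean $L$-factors, times a constant depending only on the signature. The vector comes from the minimal $K$-types by a differential operator of explicit order, and the integral vanishes in all lower orders. In particular we obtain a closed formula on the minimal $K$-types for all pairs. It contains a recent formula of Januszewski for a family of pairs on $U(n-1,1)\supset U(n-2,1)$.

## 1. Introduction

Let $p\ge1$, $q\ge0$ and $n=p+q\ge2$. Let $G=U(p,q)\supset G'=U(p-1,q)$, with standard maximal compact subgroups $K\supset K'$. For irreducible tempered representations $\pi$ of $G$ and $\sigma$ of $G'$ put $\Pi=\pi\otimes\sigma^\vee$ and
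$$I(v,v')=\int_{G'}\langle\Pi(g)v,v'\rangle\,dg .$$
We normalize $dg$ so that the matching measure on the compact dual $U(n-1)$ has volume $1$.

This integral is the factor at a real place in the formula of Ichino–Ikeda and N. Harris [II, NH]. Januszewski [J, Theorem A] found its exact value on the minimal $K$-types when $q=1$, $\pi$ is a discrete series, and the parameter of $\sigma$ arises from that of $\pi$ by dropping the last entry and shifting the others by $\pm\frac12$ in a prescribed way.

We remove the restrictions on the signature and on the position of $\sigma$. For most pairs the integral vanishes on the minimal $K$-types, so we also have to find the vectors on which to evaluate it.

### 1.1. The local result

Let $V=\mathbf C^p\oplus\mathbf C^q=V^+\oplus V^-$. Let $e\in V^+$ be a standard basis vector, $e^*$ the corresponding coordinate, and $W=\ker e^*$, so that $G'$ acts on $W$. Let $\mathfrak p$ be the space of endomorphisms of $V$ which interchange $V^+$ and $V^-$. We identify it with its dual by the trace form.

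From now on $\pi$ and $\sigma$ are discrete series or non-zero limits of discrete series, with minimal types $\tau$ and $\tau'$. Write their Harish-Chandra parameters as
$$\lambda_1\ge\dots\ge\lambda_n\ \text{ in }\mathbf Z+\tfrac{n-1}2,\qquad \nu_1\ge\dots\ge\nu_{n-1}\ \text{ in }\mathbf Z+\tfrac n2 .$$
Each entry carries the sign of the block, $V^+$ or $V^-$, to which it belongs. Consecutive equal entries have opposite signs.

Merge the two lists into $x_1\ge\dots\ge x_{2n-1}$, with signs $\epsilon_t$. We call $x_t$ a *letter*, of *kind* $\lambda$ or $\nu$. The pair is *relevant* if
$$\epsilon_t=(-1)^{t-1}\ \text{ for letters of kind }\lambda,\qquad \epsilon_t=(-1)^t\ \text{ for letters of kind }\nu. \tag{1.1}$$
This is He's form of the Gan–Gross–Prasad condition [He]. Put $b_r=\prod_{0\le k<r}k!$ and
$$\mathcal L(\lambda,\nu)=\frac{\prod_{i,j}\Gamma(|\lambda_i-\nu_j|+\frac12)}{\prod_{i<k}\Gamma(\lambda_i-\lambda_k+1)\prod_{j<l}\Gamma(\nu_j-\nu_l+1)},$$
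$$m=\frac12\Big(\sum_{i,j}|\lambda_i-\nu_j|-\sum_{i<k}(\lambda_i-\lambda_k)-\sum_{j<l}(\nu_j-\nu_l)-q\Big).$$

To define the test vector, consider pairs of full flags
$$V=F^0\supset\dots\supset F^n=0,\qquad 0=E_0\subset\dots\subset E_{n-1}=W .$$
Attach to the letter $x_t$ the line $\ell_t=F^{i-1}/F^i$ if $x_t$ is $\lambda_i$, and $\ell_t=(E_j/E_{j-1})^{-1}$ if $x_t$ is $\nu_j$. Let $Z$ be the variety of pairs of flags of graded subspaces for which each $\ell_t$ has sign $\epsilon_t$. By the Borel–Weil theorem
$$\tau\otimes\tau'^\vee=H^0\Big(Z,\bigotimes_t\ell_t^{\kappa_t}\Big),$$
where the $\kappa_t$ are the entries of the highest weights of $\tau$ and $\tau'$. The standard positive form on $V$ gives metrics on the $\ell_t$. We normalize the inner product of $\Pi$ so that on this space it is the $L^2$-product for the invariant probability measure on $Z$.

Suppose that the first $c$ letters comprise $i$ of kind $\lambda$ and $j$ of kind $\nu$, and put $h=h_c=i-j$. For $N\in\operatorname{End}V$ enlarge the natural map $E_j\to V/F^i$ to a square matrix by adding
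$$\text{the columns }e,Ne,\dots,N^{h-1}e\ \ (h\ge0),\quad\text{or the rows }e^*N,\dots,e^*N^{-h}\ \ (h\le0). \tag{1.2}$$
Let $\Delta_c$ be its determinant. For a relevant pair, $(F,E)\in Z$ and $N\in\mathfrak p$, the matrix consists of two square blocks, one of each sign, with determinants $\Delta_c^\pm$. Put
$$\Phi=\prod_{c=1}^{2n-2}(\Delta_c^+)^{g_c^+}(\Delta_c^-)^{g_c^-},\qquad g_c^\pm=x_c-x_{c+1}\mp\frac{\epsilon_c+\epsilon_{c+1}}4 .$$
By Lemma 2.1, $\Phi$ belongs to $(\mathrm{Sym}^m\mathfrak p\otimes\tau\otimes\tau'^\vee)^{K'}$. For any $P$ in this space let $v_P\in\Pi$ be the vector obtained by letting $\mathrm{Sym}^m\mathfrak p$ act on $\tau$ through symmetrization.

Finally let $N_W$ denote the compression of $N$ to $W$. Let $\Omega$ be the set of $(F,E,N)\in Z\times\mathfrak p$ such that $NF^{i-1}\subset F^i$, $N_WE_j\subset E_{j-1}$ and $\Delta_c\ne0$ for all $i,j,c$.

**Theorem A.** *If $(\pi,\sigma)$ is not relevant, then $I=0$. If it is relevant, the following holds.*

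*(i) We have*
$$I(v_\Phi,v_\Phi)=(p-1)!\;b_{n-1}\;\mathcal L(\lambda,\nu).$$

*(ii) If $v$ is obtained from $\tau\otimes\tau'^\vee$ by elements of degree less than $m$ in the enveloping algebra of $G\times G'$, then $I(v,v)=0$.*

*(iii) The set $\Omega$ is one orbit of $K'_{\mathbf C}$. For every $P\in(\mathrm{Sym}^m\mathfrak p\otimes\tau\otimes\tau'^\vee)^{K'}$ the quotient $P/\Phi$ has a constant value $a$ on $\Omega$, and $I(v_P,v_P)=|a|^2I(v_\Phi,v_\Phi)$.*

By multiplicity one [SZ], $I$ is a constant times $\ell\otimes\bar\ell$, where $\ell$ is the invariant functional with $\ell(v_\Phi)=1$. Part (i) gives this constant.

Recall that
$$L(s,\pi\times\sigma^\vee)=\prod_{i,j}\Gamma_{\mathbf C}(s+|\lambda_i-\nu_j|),\qquad L(s,\pi,\mathrm{Ad})=\Gamma_{\mathbf R}(s+1)^n\prod_{i<k}\Gamma_{\mathbf C}(s+\lambda_i-\lambda_k).$$
The powers of $2\pi$ in these factors are accounted for by $m$. Thus for $v=(2\pi)^{-m}v_\Phi$, part (i) reads
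$$I(v,v)=c_{p,q}\,\frac{L(\frac12,\pi\times\sigma^\vee)}{L(1,\pi,\mathrm{Ad})\,L(1,\sigma,\mathrm{Ad})},$$
with $c_{p,q}>0$ independent of $\pi$ and $\sigma$. So $v$ plays the role that the spherical vector plays at an unramified place.

### 1.2. The minimal $K$-types

Let $\lambda^K$ and $\nu^K$ be the infinitesimal characters of the $U(p)$-factor of $\tau$ and of the $U(p-1)$-factor of $\tau'$, written in decreasing order.

**Theorem B.** *The form $I$ is non-zero on $\tau\otimes\tau'^\vee$ if and only if the pair is relevant and $\tau'\subset\tau|_{K'}$. In that case let $\iota:\tau'\to\tau$ be an isometric $K'$-embedding. Then for $f\in\tau$ and $u\in\tau'$,*
$$I(f\otimes\bar u,f\otimes\bar u)=C_\infty\,|\langle f,\iota u\rangle|^2,\qquad C_\infty=\frac{b_{n-1}}{\prod_{j<l}(\nu^K_j-\nu^K_l)}\cdot\frac{\mathcal L(\lambda,\nu)}{\mathcal L(\lambda^K,\nu^K)} .$$

For discrete series, section 7.2 turns $C_\infty$ into a product of linear factors and recovers the formula of [J]. We do not treat other tempered representations, and we give no closed formula for vectors of order greater than $m$.

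### 1.3. The argument

The proof has four steps.

(1) *Reduction of words* (section 3). We attach a variety $Y$ with an action of $H=GL(W)$ to the sequence of letters. Deleting the first letter corresponds to passing to an open subset of $Y$. Deletions, insertions and a Fourier transform reduce every relevant sequence to the trivial one.

(2) *The complex group* (section 4). The $H$-invariant distributions on $Y$ form a space of dimension at most one. Under a deletion their value on the spherical vector changes by an explicit Gamma factor.

(3) *Duality* (section 5). Flensted-Jensen duality expresses $I(v,v)$ as the value of such a distribution $\Lambda_{v,v}$ on the spherical vector.

(4) *Symbols* (section 6). The reductions are compatible with $v\mapsto\Lambda_{v,v}$ and with the principal symbol of $v$ on $\Omega$. The Gamma factors multiply to $\mathcal L(\lambda,\nu)$.

### 1.4. Prior work

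The closest result is [J], which uses Gelfand–Tsetlin bases, the multiplicity freeness of the $K$-types for $q=1$, and a multiple series summation. We refer to its introduction for earlier computations with $n=3$. Our proof does not depend on [J].

The criterion for $I\ne0$ is known, by He [He], Xue [X] and Beuzart-Plessis [BP]. What is new here is the test vector, its order and the value. The pairs of discrete series in Theorem B are the elementary pairs classified by Harris, Kobayashi and Speh [HKS]. A preliminary manuscript of Xue on these integrals is mentioned in [J2, §1.6]; we have not seen it.

Several ideas come from elsewhere.

- Step (3) combines the duality of [FJ] with the pairing used by Schmid and Vilonen [SV]. Flensted-Jensen's formula was applied to the non-vanishing of such periods in [Ha].
- Alternating between $GL_{r+1}\times GL_r$ and $GL_r\times GL_r$ is the standard recursion for Rankin–Selberg integrals. It is applied to open orbit integrals in [LLSS]. Lemma 4.1 is the spherical case of those integrals and is not new.
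- Removing and inserting letters is modelled on the theta inductions of [He] and [X].
- The filtration by normal order and vanishing on the boundary of an open orbit are used for Rankin–Selberg functionals in [J2].

## 2. Setting

### 2.1. The polynomial $\Phi$

**Lemma 2.1.** *For a relevant pair the blocks in (1.2) are square, the $g_c^\pm$ are non-negative integers, and $\Phi\in(\mathrm{Sym}^m\mathfrak p\otimes\tau\otimes\tau'^\vee)^{K'}$.*

*Proof.* Each letter is a step of the path $c\mapsto h_c$. Since $h_c\equiv c\bmod2$, condition (1.1) says that a step between the heights $k$ and $k+1$ has sign $(-1)^k$. Among the first $c$ letters, the excess of kind $\lambda$ over kind $\nu$ is therefore $\lceil h_c/2\rceil$ for the sign $+$ and $\lfloor h_c/2\rfloor$ for the sign $-$. As $N^ke$ and $e^*N^k$ have sign $(-1)^k$, the blocks are square.

Consecutive letters of the same kind have opposite signs and an integral difference. Consecutive letters of different kinds have the same sign and a difference in $\frac12+\mathbf Z_{\ge0}$. Hence $g_c^\pm\in\mathbf Z_{\ge0}$.

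The Blattner parameters are
$$\kappa_t=x_t+\tfrac12+\epsilon_t\Big(\sum_{s<t}\epsilon_s-\tfrac12\sum_s\epsilon_s\Big),$$
with $s$ restricted to letters of the kind of $x_t$. By (1.1) the sum of the signs of the $\lambda$'s before $x_t$ exceeds that of the $\nu$'s by $1$ for $t$ even and by $0$ for $t$ odd. Therefore, with $s$ now unrestricted,
$$\kappa_t\equiv x_t+\frac{\epsilon_t}2\sum_{s<t}\epsilon_s\equiv\sum_{c\ge t}g_c^{\epsilon_t}, \tag{2.1}$$
where $\equiv$ means equality up to a constant depending only on $\epsilon_t$.

Now $\Delta_c^\epsilon$ is a $K'$-invariant section of the product of the $\ell_t$ with $t\le c$ and $\epsilon_t=\epsilon$. The product of all $\ell_t$ of one sign is $K'$-equivariantly trivial. So $\Phi$ is an invariant section of $\bigotimes\ell_t^{\kappa_t}$.

It remains to compute the degree in $N$. We have $\deg\Delta_c=h_c(h_c-1)/2$. The gap $x_c-x_{c+1}$ occurs in the three sums defining $m$ with total coefficient $h_c(h_c-1)$. The difference $\delta(h_c)=\deg\Delta_c^+-\deg\Delta_c^-$ satisfies $\delta(2k)=-k$ and $\delta(2k+1)=k$. Hence
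$$\sum_c\frac{\epsilon_c+\epsilon_{c+1}}4\,\delta(h_c)=\sum_t\frac{\epsilon_t}4\big(\delta(h_{t-1})+\delta(h_t)\big)=\frac q2,$$
because a positive letter contributes $0$ and each of the $2q$ negative letters contributes $\frac14$. Thus $\deg\Phi=m$. ∎

### 2.2. Words

The induction needs a larger class of data. A *word* $x$ of rank $r$ is a weakly decreasing sequence of letters, each with a kind and a sign, together with a further sign $\eta$. Letters of the same kind differ by integers and letters of different kinds by elements of $\frac12+\mathbf Z$. Consecutive equal letters have opposite signs. Words are taken up to a common translation.

There are $r$ letters of kind $\nu$. Their signs give the signature of a graded space $W=W^+\oplus W^-$ of dimension $r$. Put $H=GL(W)$ and $C=GL(W^+)\times GL(W^-)$, and write $\mathrm{Fl}$ for the full flag variety. Words are of two types.

- **Type B.** There are $r+1$ letters of kind $\lambda$. Their signs give the signature of $V=W\oplus\mathbf Ce$, where $e$ has sign $\eta$. Put $Y=\mathrm{Fl}(V)\times \mathrm{Fl}(W)$. The word is relevant if the signs $\eta\epsilon_t$ satisfy (1.1).
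- **Type F.** There are $r$ letters of kind $\lambda$. Their signs give the signature of $V=W$. Put $Y=W^*\times \mathrm{Fl}(W)\times \mathrm{Fl}(W)$, with points $(\zeta,F,E)$. The word is relevant if the signs $-\eta\epsilon_t$ satisfy (1.1).

The pair $(\pi,\sigma)$ gives a word of type B with $r=n-1$ and $\eta=+$. Define $\ell_t$ and $Z\subset Y$ as before, requiring $\zeta\in(W^\eta)^*$ in type F.

With $\rho_t$ the entry of the half sum of positive roots of $GL(V)$ or $GL(W)$ belonging to $x_t$, put
$$\mathcal V=\bigotimes_t\ell_t^{x_t}\otimes\omega_Y^{1/2}=\bigotimes_t\ell_t^{x_t-\rho_t}\qquad\text{(times $(\det W)^{1/2}$ in type F).}$$
Since $\bigotimes_t\ell_t$ is trivial and $\det W$ is a product of some of the $\ell_t^{-1}$, this is a well-defined $H$-equivariant line bundle.

For any sequence $y$ of letters of one of the two types put
$$\mathcal L(y)=\prod_{\substack{t<u\\ \text{different kinds}}}\Gamma(y_t-y_u+\tfrac12)\prod_{\substack{t<u\\ \text{same kind}}}\Gamma(y_t-y_u+1)^{-1},\qquad \mathcal Z(y)=\frac{\mathcal L(y)}{b_r}.$$

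The standard bases give models over $\mathbf Z$ of all our varieties, groups and bundles. We give the unit disc in $\mathbf C$ measure $1$. A volume form then defines a measure, and on quotients of our groups we use the invariant forms which are generators over $\mathbf Z$. The metric on $\bigotimes\ell_t^{-2\rho_t}$ gives $\mathrm{Fl}(\mathbf C^r)$ the volume $1/b_r$.

### 2.3. Modules and distributions

Let $\mathcal N$ be the normal bundle of $Z$ in $Y$, of rank $d$. Let
$$M=\Gamma\big(Y,\mathcal H^d_Z(\mathcal V)\big)$$
be the global sections of the algebraic local cohomology sheaf. In local coordinates $(y,t)$ with $Z=\{t=0\}$, and a local frame of $\mathcal V$, a section is a finite sum
$$v=\sum_\alpha v_\alpha(y)\,\partial_t^\alpha[1/t_1\cdots t_d].$$
Let $M_{\le k}$ consist of the sections with $|\alpha|\le k$. The terms with $|\alpha|=k$ define the *symbol of order $k$*. It is a section of $\mathcal V\otimes\det\mathcal N$ over the conormal bundle $T^*_ZY$, homogeneous of degree $k$. The action of a Lie algebra element multiplies symbols by the corresponding component of the moment map, up to sign.

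We use the following standard fact [HMSW]. In type B, translate the word so that $\lambda_i-\rho_i\in\mathbf Z$. Then $M$ is the Harish-Chandra module of the irreducible tempered representation $\pi\otimes\sigma^\vee$ with these parameters and signs, and $M_{\le0}=\tau\otimes\tau'^\vee$.

For $v,v'\in M$ put
$$S(v,v')=\sum_{\alpha,\beta}v_\alpha\overline{v'_\beta}\;\partial_t^\alpha\bar\partial_t^\beta\delta(t).$$
This is a generalized section of $|\mathcal V|^2=\mathcal V\otimes\overline{\mathcal V}$. It is independent of the coordinates: this is clear in order $0$, and $S$ is linear over differential operators in $v$ and antilinear in $v'$.

Let $\mathcal S$ be the space of Schwartz sections of $|\mathcal V^{-1}\otimes\omega_Y|^2$. Its dual is the space of tempered generalized sections of $|\mathcal V|^2$. Let $\mathcal D(x)$ be the space of $H$-invariant elements of the dual. Let $w\in\mathcal S$ be the positive section of norm $1$, multiplied in type F by $e^{-|\zeta|^2}$.

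## 3. Reduction of words

### 3.1. Cotangent vectors

By the moment maps of the flag varieties, a covector at $(F,E)$ is a pair of endomorphisms $N,N'$ with $NF^{i-1}\subset F^i$ and $N'E_j\subset E_{j-1}$. In type F there is a further component $z\in W$, which pairs with $\dot\zeta$ to $-\dot\zeta(z)$. The moment map of $H$ is
$$\mu=N_W+N'\ \ \text{(type B)},\qquad \mu=N+N'+z\zeta\ \ \text{(type F)}.$$
The covector is conormal to $Z$ when $N,N'$ are odd and $z\in W^{-\eta}$.

In type B define $\Delta_c$ by (1.2). In type F use the columns $z,Nz,\dots,N^{h-1}z$, or the rows $\zeta,\zeta N,\dots,\zeta N^{-h-1}$. Put
$$\Omega=\{\xi\in T_Z^*Y:\ \mu(\xi)=0,\ \Delta_c(\xi)\ne0\text{ for all }c\}.$$
For the word of $(\pi,\sigma)$ this agrees with section 1.1. At the points of $\Omega(\mathbf Z)$ the $\Delta_c$ are required to be units.

### 3.2. Symmetries

There are three symmetries. They preserve relevance and $\mathcal Z(x)$.

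**(S1)** In type B, replace $V,W,e$ by $V^*,W^*,e^*$ and the flags by their annihilators. The word is reversed and negated.

**(S2)** In type F, interchange the two flags. The word is reversed and negated, and the kinds are exchanged.

**(S3)** In type F, replace $W$ by $W^*$, $(F,E)$ by $(E^\perp,F^\perp)$, and $(\zeta,z)$ by $(z,-\zeta)$. The kinds are exchanged, the order is kept, and $\eta$ becomes $-\eta$.

The first two are isomorphisms of all the data. The third is an isomorphism of cotangent and conormal bundles. On $\mathcal S$ and its dual it acts by the Fourier transform in $\zeta$, with kernel $e^{\zeta z-\overline{\zeta z}}$. This is $H$-equivariant because of the factor $\omega_Y^{1/2}$, and it fixes $w$.

On $\mu=0$ all three match the $\Delta_c$ up to sign. To see this, note that for $h\ge0$, $\Delta_c$ is the determinant of $F^i\oplus E_j\oplus\mathbf C^h\to V$. In type F with $h\le0$ it is the determinant of $F^i\oplus E_j\to W\oplus\mathbf C^{-h}$, where the added rows may be evaluated on either summand. Replacing $N$ by $N'=-N-z\zeta$ changes the added rows or columns by a triangular matrix with diagonal entries $\pm1$. This proves the claim for (S2), and for (S3), which transposes the matrix.

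For (S1) and $h\ge1$, $\Delta_c$ is the determinant of $F^i\oplus\mathbf C^{h-1}\to V/(E_j+\mathbf Ce)$, with added columns $Ne,\dots,N^{h-1}e$. The transpose is the matrix (1.2) of the reversed word, at height $1-h$. Since (S1) is an involution, this also covers $h\le0$.

### 3.3. Deletions

A word of rank $r\ge1$ is *deletable* if it has type B and begins with kind $\lambda$, or has type F and begins with kind $\nu$. Then $\Delta_1$ is an $H$-invariant section of $\ell_1$ on $Y$. Put $Y^\circ=\{\Delta_1\ne0\}$.

If $\epsilon_1=-\eta$, then $Z\cap Y^\circ=\emptyset$. Suppose that $\epsilon_1=\eta$. Removing the first letter gives a word $x^\flat$ of the other type, with the same $\eta$. It is relevant if and only if $x$ is. We mark its data with $\flat$.

**(D1) Type B.** On $Y^\circ$ we have $F^1=\ker(e^*+\zeta)$ with $\zeta\in W^*$. Let $s:W\to F^1$ be the inverse of the projection along $e$. Then $(F,E)\mapsto(\zeta,s^{-1}F,E)$ identifies $Y^\circ$ with $Y^\flat$, and $Z\cap Y^\circ$ with $Z^\flat$.

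This map is equivariant for the stabilizer of $e$ in $GL(V)$. Comparing moment maps for that group gives
$$z=s^{-1}Ne,\qquad N_W=N^\flat+z\zeta,\qquad N^\flat=s^{-1}Ns .$$
Hence $N^ke\equiv(N^\flat)^{k-1}z$ modulo $e$, and $e^*N^k|_W\equiv-\zeta(N^\flat)^k$ modulo $\zeta$.

For $h\ge1$ use the column $e$ to divide by $\mathbf Ce$. For $h\le0$ note that the row $e^*+\zeta$ of $V/F^i$ restricts to $\zeta$ on $W$. In both cases we find $\Delta_c=\pm\Delta^\flat_{c-1}$.

**(D2) Type F.** Write $W=W^\flat\oplus\mathbf Ce$ with $e$ of sign $\eta$. Every point of $Y^\circ$ can be moved by $H$ so that $\zeta=e^*$ and $E_1=\mathbf Ce$. This gives
$$Y^\circ=H\times_{H^\flat}Y^\flat,\qquad Z\cap Y^\circ=C\times_{C^\flat}Z^\flat,$$
where $V^\flat=W$ and $E^\flat=E\cap W^\flat$.

Covectors along $Y^\flat$ with $\mu=0$ correspond, by restriction, to covectors of $Y^\flat$ with $\mu^\flat=0$. Here $N^\flat=N$, and $z=-Ne$ because $N'e=0$.

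For $h\ge0$ the vector $e\in E_j$ and the added columns are $e,-Ne,\dots,-N^he$. For $h<0$ the row $\zeta=e^*$ eliminates the column $e$. Again $\Delta_c=\pm\Delta^\flat_{c-1}$.

In both cases $\Delta_1$ trivializes $\ell_1$ and identifies $\mathcal V|_{Y^\flat}$ with $\mathcal V^\flat$. It also identifies $\det\mathcal N|_{Z^\flat}$ with $\det\mathcal N^\flat$, since the additional normal directions in (D2) form a space of the shape $U\oplus U^*$. All these identifications are defined over $\mathbf Z$.

Let $x[a]$ be the word $x$ with its first letter increased by an integer $a\ge0$. It has the line bundle $\mathcal V\otimes\ell_1^a$, and $x[a]^\flat=x^\flat$. By quasi-coherence we have:

**(E)** If $v$ is a section of $\mathcal H_Z^d(\mathcal V)$ over $Y^\circ$, then for large $a$ the section $\Delta_1^av$ extends to an element of the module $M$ of $x[a]$.

The extension is unique and inherits the order and the $C$-invariance of $v$. Indeed, symbols are sections of vector bundles on the irreducible variety $Z$.

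### 3.4. The induction

**Lemma 3.1.** *Let $\mathcal P$ be a property of words which holds in rank $0$ and is invariant under (S1)–(S3). Suppose that for deletable words with $\epsilon_1=\eta$:*

*(a) $\mathcal P(x^\flat)$ implies $\mathcal P(x)$;*

*(b) if $\mathcal P(x[a])$ holds for all $a\ge0$, then $\mathcal P(x^\flat)$ holds.*

*Then $\mathcal P$ holds for all relevant words. If it also holds for the deletable words with $\epsilon_1=-\eta$, then it holds for all words.*

*Proof.* We use induction on the length. A word of type F becomes deletable after applying (S3) if necessary, and is then covered by the hypotheses.

For a word $x$ of type B we use a second induction, on the number $k$ of letters before the first one of kind $\lambda$. If $k=0$, then $x$ is deletable.

Let $k>0$. By (S1) it suffices to treat the reversed word $\bar x$. We have $\bar x=y^\flat$, where $y$ is obtained by prefixing a large letter of kind $\nu$ and sign $\eta$. Applying (S2) and (S3) to $y[a]$ gives a word of type F which consists of $x$ followed by one letter of kind $\nu$. It is deletable. If its first sign is the required one, deletion gives a word of type B of the same length as $x$, with $k-1$ in place of $k$. Otherwise the last hypothesis applies.

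So $\mathcal P(y[a])$ holds for all $a$, and (b) applies. If $x$ is relevant, so are all words used, and the last hypothesis is not needed. ∎

**Lemma 3.2.** *For a relevant word and $R=\mathbf Z$ or $\mathbf C$, the set $\Omega(R)$ is non-empty and $C(R)$ acts on it simply transitively.*

*Proof.* The symmetries and (D1) identify the sets $\Omega(R)$. Under (D2) we have $\Omega(R)=C(R)\times_{C^\flat(R)}\Omega^\flat(R)$, because $C(R)$ is transitive on the pairs $(\zeta,e)$ of sign $\eta$ with $\zeta(e)=1$. Apply Lemma 3.1. ∎

Consequently the $C$-invariant sections of $\mathcal V\otimes\det\mathcal N$ over $\Omega$ form a line. Since $\Omega$ is stable under scaling of covectors, they are homogeneous of some degree $m(x)$.

For $v\in M^C_{\le m(x)}$ let $|v|_\Omega$ be the absolute value of its symbol of order $m(x)$ at a point of $\Omega(\mathbf Z)$, measured against a generator over $\mathbf Z$ of the fibre. By Lemma 3.2 it does not depend on the point. Deletions do not change $m(x)$.

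## 4. Invariant distributions of the complex group

Signs play no role in this section. Every sequence of letters can be given relevant signs, so we may assume that all words are relevant.

### 4.1. A Gamma integral

Consider the alternating order of kinds, $\lambda\nu\lambda\cdots\lambda$ in type B and $\nu\lambda\cdots\nu\lambda$ in type F. Its determinants $\Delta_c$ involve neither $N$ nor $z$. We call them $f_c$.

Give the letters arbitrary complex values $y_1,y_2,\dots$ in this order, and put $s_c=y_c-y_{c+1}-\frac12$. The bundle $|\mathcal V|^2$ and the section $w$ still make sense. For $\operatorname{Re}s_c\ge0$,
$$D_y=\prod_c|f_c|^{2s_c}$$
is an $H$-invariant section of $|\mathcal V|^2$.

**Lemma 4.1.** $D_y(w)=\mathcal Z(y)$.

*Proof.* Write $D_y(w)/\mathcal L(y)$ as $R_B(s_1,\dots,s_{2r})$ in type B and as $R_F(s_1,\dots,s_{2r-1})$ in type F. By (S1) and (S2) both functions are invariant under reversal of their arguments.

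Let $g$ be a standard complex Gaussian matrix with rows $1,\dots,r$ and columns $0,\dots,r$. Let $\phi_{2i-1}$ and $\phi_{2i}$ be its minors in the rows $1,\dots,i$ and the columns $0,\dots,i-1$, respectively $1,\dots,i$. We compute $J=\mathbb E\prod_c|\phi_c|^{2s_c}$ in two ways.

First apply Gram–Schmidt to the rows. The squared length obtained from row $i$ has a Gamma distribution with parameter $r+2-i$, and it occurs with exponent $\sum_{c\ge2i-1}s_c$. The lengths are independent of each other and of the resulting orthonormal rows. The average over the latter is $b_{r+1}b_r$ times the integral of type B. Thus
$$J=b_r\,D_{(y_1,\dots,y_{2r+1})}(w)\prod_{i=1}^r\Gamma(y_{2i-1}-y_{2r+1}+1).$$

Now apply Gram–Schmidt to the columns $1,\dots,r$ instead. Column $j$ gives the parameter $r+1-j$ and the exponent $\sum_{c\ge2j}s_c$. What remains is a Gaussian vector next to a unitary matrix. After transposition its average is $b_r^2$ times the integral of type F. Thus
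$$J=b_r\,D_{(y_1,\dots,y_{2r})}(w)\prod_{j=1}^r\Gamma(y_{2j}-y_{2r+1}+\tfrac12).$$

Hence $R_B(s_1,\dots,s_{2r})=R_F(s_1,\dots,s_{2r-1})$. By the reversal symmetry this also equals $R_F(s_2,\dots,s_{2r})$. Iterating the shift shows that $R_F$ is constant. At $s=0$ in type F we have $D_y(w)=b_r^{-2}$ and $\mathcal L(y)=b_r^{-1}$. ∎

### 4.2. Restriction to $Y^\circ$

For deletable $x$ we define $\mathcal D(x)\to\mathcal D(x^\flat)$, $D\mapsto D^\flat$. In (D1) it is restriction to $Y^\circ$. In (D2) it is restriction followed by Frobenius descent:
$$D(\varphi)=\int_{H/H^\flat}D^\flat\big((h^{-1}\varphi)|_{Y^\flat}\big)\,dh\qquad(\varphi\text{ compactly supported in }Y^\circ). \tag{4.1}$$
This formula is a bijection between invariant tempered distributions on $Y^\circ$ and on $Y^\flat$ [AG2].

**Lemma 4.2.** *The map $D\mapsto D^\flat$ is injective. Every element of $\mathcal D(x^\flat)$ comes from $\mathcal D(x[a])$ for large $a$.*

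*Proof.* We begin with the second assertion. A tempered distribution on $Y^\circ$ extends to $Y$ [AG1]. If it is invariant, the derivatives of the extension along the Lie algebra of $H$ are supported on $\Delta_1=0$ and have finite order. They are therefore killed by $|\Delta_1|^{2a}$ for large $a$. Since $H$ is connected, the product of the extension with $|\Delta_1|^{2a}$ lies in $\mathcal D(x[a])$.

Now let $D\ne0$ be invariant and supported on the smooth divisor $\Delta_1=0$. Choose $a,b\ge0$ such that $\Delta_1^a\bar\Delta_1^bD$ is non-zero and is killed by $\Delta_1$ and $\bar\Delta_1$. It is $\delta(\Delta_1)$ times an invariant generalized section of $|\mathcal V|^2\otimes\ell_1^{a+1}\otimes\bar\ell_1^{b+1}$ on the divisor.

We use the following consequence of the Harish-Chandra homomorphism, for a $\mathfrak{gl}_r$-module with infinitesimal character $\chi$.

- If $u\ne0$ is killed by the $E_{ir}$, $i<r$, and $E_{rr}u=cu$, then $c-\frac{r-1}2$ is an entry of $\chi$.
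- If $u\ne0$ is killed by the $E_{1i}$, $i>1$, and $E_{11}u=cu$, then $c+\frac{r-1}2$ is an entry of $\chi$.

We apply it to the holomorphic action of $\mathfrak{gl}(W)$ on generalized sections.

In (D1) the divisor is $\{e\in F^1\}$. It fibres over the homogeneous space of hyperplanes $W_1=F^1\cap W$. Restrict the invariant section to the fibre $\mathrm{Fl}(F^1)\times \mathrm{Fl}(W)$ over $W_1=\langle e_1,\dots,e_{r-1}\rangle$. The subgroup of $H$ fixing $W_1$ pointwise acts trivially on $F^1$. Pairing with a suitable test section on $\mathrm{Fl}(F^1)$ gives a generalized section $u\ne0$ on $\mathrm{Fl}(W)$, of infinitesimal character $-\nu$, with
$$E_{ir}u=0\ \ (i<r),\qquad E_{rr}u=-\big(\lambda_1-\tfrac r2+a+1\big)u .$$
Hence $\nu_j=\lambda_1+a+\frac12$ for some $j$. This is impossible because $\lambda_1$ is the first letter.

In (D2) the divisor is $\{\zeta(E_1)=0\}$. Restrict to the fibre over $E_1=\mathbf Ce_1$. The subgroup acting trivially on $W/E_1$ fixes $\zeta$ and the flag $E$. In the same way we obtain $u\ne0$ on the variety of flags $F$, of infinitesimal character $\lambda$, with
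$$E_{1i}u=0\ \ (i>1),\qquad E_{11}u=\big(\nu_1-\tfrac{r-1}2-\tfrac12+a+1\big)u .$$
Hence $\lambda_i=\nu_1+a+\frac12$ for some $i$, which is again impossible. ∎

**Proposition 4.3.** *For every word, $D\mapsto D(w)$ is injective on $\mathcal D(x)$. For deletable $x$ and $D\in\mathcal D(x)$,*
$$\frac{D(w)}{\mathcal Z(x)}=\frac{D^\flat(w^\flat)}{\mathcal Z(x^\flat)} . \tag{4.2}$$

*Proof.* We first prove (4.2) assuming $\dim\mathcal D(x)\le1$. Let $y$ consist of the letters of $x$ in the alternating order, keeping the order within each kind. Put $y(t)_c=y_c-ct$. By [At], $D_{y(t)}$ continues to a meromorphic family of tempered distributions. (In type F it is the restriction of a family of type B.) Its leading Laurent coefficient $D$ at $t=0$ is a non-zero element of $\mathcal D(x)$, and therefore spans it.

The first letters of $x$ and $y$ agree, and $f_c=\pm f^\flat_{c-1}$ by section 3.3. Hence $(D_{y(t)})^\flat=D_{y(t)^\flat}$. So the Laurent expansion of $D_{y(t)^\flat}$ has no terms of lower order, and has the coefficient $D^\flat$ in the order of $D$.

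The quotient $\mathcal Z(y(t))/\mathcal Z(y(t)^\flat)$ involves only differences between the first letter and the others. It is holomorphic at $t=0$, with the non-zero value $\mathcal Z(x)/\mathcal Z(x^\flat)$. Now Lemma 4.1 gives (4.2).

We apply Lemma 3.1 to the injectivity statement. It holds in rank $0$ and is invariant under the symmetries.

If it holds for $x^\flat$, then $\dim\mathcal D(x)\le1$ by Lemma 4.2. Then (4.2) and Lemma 4.2 give it for $x$.

If it holds for all $x[a]$, write a given element of $\mathcal D(x^\flat)$ as $D^\flat$ with $D\in\mathcal D(x[a])$. By (4.2), $D^\flat(w^\flat)=0$ implies $D=0$. This proves injectivity for all words, and with it (4.2). ∎

## 5. From the real group to the complex group

Let $x$ be of type B. Interchanging $V^+$ and $V^-$ if necessary, we are in the setting of the introduction. Put $\mathbf G=GL(V)\times GL(W)$, and let $\mathbf U$ be its standard maximal compact subgroup. Let $\mathbf k_0\oplus\mathbf p_0$ be the Cartan decomposition of the Lie algebra of $G\times G'$, and let $\mathfrak p_0'$ be the corresponding space for $G'$.

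Let $\theta$ be the involution of $M$ which is $1$ on $M_{\le0}$, commutes with $\mathbf k_0$ and anticommutes with $\mathbf p_0$. It is a multiple of the action of the element of $C$ which is $\pm1$ on $W^\pm$. In particular it is a scalar on $M^C$.

**Lemma 5.1.** *For $v,v'\in M$ and $X\in\mathbf p_0$,*
$$\big\langle\exp(X/2)\,S(v,v'),\,w\big\rangle=\operatorname{vol}(Z)\,\langle\Pi(\exp X)v,\theta v'\rangle,\qquad \operatorname{vol}(Z)=\frac1{b_pb_{p-1}b_q^2}.$$

*Proof.* An element $A$ of the real Lie algebra of $\mathbf G$ sends $S(v,v')$ to $S(Av,v')+S(v,Av')$. Since $w$ is $\mathbf U$-invariant, Hermitian matrices are self-adjoint for the form $B(v,v')=\langle S(v,v'),w\rangle$. The same is true for $\langle v,\theta v'\rangle$. The two forms are proportional because $M$ is irreducible, and comparison on $M_{\le0}$ gives the factor $\operatorname{vol}(Z)$.

Replace $X$ by $tX$. Both sides of the asserted identity are real analytic in $t$. The $k$-th derivative of the left side at $0$ is
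$$2^{-k}\sum_j\binom kjB(X^jv,X^{k-j}v')=B(X^kv,v'),$$
which is also that of the right side. ∎

**Proposition 5.2.** *For every word and $v,v'\in M^C$ the integral*
$$\Lambda_{v,v'}(\varphi)=\int_{H/C}\langle hS(v,v'),\varphi\rangle\,dh$$
*converges absolutely, and the integral of the absolute value is a continuous seminorm on $\mathcal S$. Thus $\Lambda_{v,v'}\in\mathcal D(x)$. It vanishes if $v$ or $v'$ lies in $\mathfrak hM$, where $\mathfrak h=\mathfrak{gl}(W)$. In the setting of the introduction,*
$$I(v,\theta v')=(p-1)!\;b_{n-1}^2\;\Lambda_{v,v'}(w). \tag{5.1}$$

*Proof.* Let $x$ first be of type B, and put $T=S(v,v')$.

*Measures.* Let $U_W$ be the compact unitary group of $W$. By Mostow's decomposition [Mo], $(u,X)\mapsto u\exp(X/2)C$ is a diffeomorphism $U_W\times_{K'}\mathfrak p'_0\to H/C$.

Let $dX$ be the product measure in the entries of the upper right block of $X$. Give $U_W/K'$ the matching invariant measure $du$. Its volume is $\gamma=b_{p-1}b_q/b_{n-1}$.

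The differential of the map is
$$(iA,A')\longmapsto\cosh(\tfrac12\operatorname{ad}X)\,iA+\frac{\sinh(\frac12\operatorname{ad}X)}{\operatorname{ad}X}A'\qquad(A,A'\in\mathfrak p_0').$$
Its determinant is $2^{-\dim\mathfrak p_0'}j(X)$, where $j(X)=\det(\sinh\operatorname{ad}X/\operatorname{ad}X)$ on $\mathfrak p_0'$. The measure on the tangent space $i\mathfrak p_0'\oplus\mathfrak p_0'$ of $H/C$ is $2^{\dim\mathfrak p_0'}dA\,dA'$. Hence $dh=j(X)\,du\,dX$.

On $G'=\exp(\mathfrak p_0')K'$ our measure is $dg=\gamma^{-1}j(X)\,dX\,dk$, with $K'$ of volume $1$. Granting convergence, Lemma 5.1 gives
$$\Lambda_{v,v'}(w)=\gamma^2\operatorname{vol}(Z)\,I(v,\theta v'),$$
which is (5.1).

*Convergence.* By [CHH] and Harish-Chandra's estimate for $\Xi$, the matrix coefficients of $\Pi$ at $\exp X$, for vectors in a fixed finite-dimensional subspace of $M$, are bounded by a multiple of
$$\beta(X)=e^{-\rho(X^+)}(1+|X|)^{k}$$
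for some $k$. Here $X^+$ is the dominant conjugate of $X\in\mathbf p_0$, and $\rho$ belongs to $G\times G'$.

If $X\in\mathfrak p_0'$ and $t_1,t_2,\dots$ are the singular values of its upper right block, then $\rho(X^+)=2\rho_{G'}(X^+)+\sum t_i$. So $\beta j$ is integrable over $\mathfrak p_0'$.

Let $g\in\mathbf G$ and $h=u\exp(X_0/2)$. By Mostow's decomposition for $\mathbf G$,
$$gh=u'\exp(X/2)\exp A,\qquad u'\in\mathbf U,\ X\in\mathbf p_0,\ A\in i\mathbf k_0 .$$
In the symmetric space $\mathbf U\backslash\mathbf G$ the points $\mathbf Ugh$ and $\mathbf Uh$ have distance $O(\log\|g\|)$, where $\|g\|$ is the larger of the operator norms of $g$ and $g^{-1}$. Their nearest points on the totally geodesic subspace $\mathbf U\exp(i\mathbf k_0)$ are $\mathbf U\exp A$ and $\mathbf U$. The nearest point projection does not increase distances, so $|A|=O(\log\|g\|)$.

It follows that the singular values of $\exp X$ and $\exp X_0$ agree up to factors bounded by a fixed power of $\|g\|$. Applying Lemma 5.1 to $e^Av$ and $e^Av'$ gives
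$$|\langle hT,g^{-1}w\rangle|\le c\,\|g\|^{k'}\beta(X_0), \tag{5.2}$$
with $c$ and $k'$ independent of $g$ and $h$.

The space $\mathcal S$ is a spherical principal series of $\mathbf G$. Its parameter lies in the closed positive chamber because the word is decreasing. By Kostant's theorem [Ko], $w$ generates its Harish-Chandra module. By the Casselman–Wallach theorem [W, Chapter 11],
$$\psi\longmapsto\int_{\mathbf G}\psi(g)\,g^{-1}w\,dg$$
maps the Schwartz algebra of $\mathbf G$ onto $\mathcal S$. This map is open, so (5.2) proves the convergence and continuity.

*Vanishing.* The form $I$ vanishes when one argument lies in $\mathfrak hM$, since the integrand is then an integrable derivative of an integrable function on $G'$. So $\Lambda_{v,v'}(w)=0$ by (5.1), and $\Lambda_{v,v'}=0$ by Proposition 4.3.

*Type F.* Write the word as $x^\flat$ with $x$ of type B. By (E), after increasing the first letter of $x$, any finitely many given sections extend to $Y$. Schwartz sections on $Y^\flat=Y^\circ$ extend by zero, continuously, to smooth sections on $Y$. All assertions follow by restriction from type B. ∎

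## 6. Proof of Theorem A

### 6.1. Deleting a letter

**Lemma 6.1.** *Let $x$ be deletable with $\epsilon_1=\eta$. For $v\in M^C_{\le k}$ there is $v^\flat\in(M^\flat)^{C^\flat}_{\le k}$ such that*
$$(\Lambda_{v,v})^\flat=\Lambda_{v^\flat,v^\flat},$$
*and such that the symbols of order $k$ of $v$ and $v^\flat$ agree on $\Omega^\flat$. Every element of $(M^\flat)^{C^\flat}_{\le k}$ arises in this way from $x[a]$ for large $a$.*

*Proof.* In (D1) let $v^\flat$ be the restriction of $v$, and use (E) for the last assertion.

In (D2) let $M^\circ$ be the module of sections over $Y^\circ$. Let $\mathfrak a$ be the ideal of $C/C^\flat$ in the affine variety $H/H^\flat$, over which $Y^\circ$ is fibred. Let $M_1\subset M^\circ$ be the sections killed by $\mathfrak a$. These are the sections without derivatives transversal to $C\times_{C^\flat}Y^\flat$.

The normal bundle of $C/C^\flat$ has trivial determinant. So restriction to the fibre identifies $M_1^C$ with $(M^\flat)^{C^\flat}$, compatibly with orders and with symbols on $\mu=0$. Write $\tilde u\in M_1^C$ for the section corresponding to $u$. The local formula for $S$ gives
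$$\langle S(\tilde u,\tilde u),\varphi\rangle=\int_{C/C^\flat}\big\langle S(u,u),(c^{-1}\varphi)|_{Y^\flat}\big\rangle\,dc .$$

Integrate this over $H/C$, and rearrange the resulting integral over $H/C^\flat$ as one over $H/H^\flat$ and $H^\flat/C^\flat$. For $\varphi$ compactly supported in $Y^\circ$ this is justified by Proposition 5.2 for $x^\flat$. We obtain (4.1) with $D^\flat=\Lambda_{u,u}$. Together with (E) this proves the last assertion, and it proves the first for $v=\tilde u$.

For general $v$ let $\mathfrak p'$ be the odd part of $\mathfrak h$. We claim that
$$M^\circ_{\le k}=(M_1)_{\le k}+\mathfrak p'M^\circ_{\le k-1}. \tag{6.1}$$
Suppose that a section of order at most $k$ is killed by $\mathfrak a^{l+1}$. Multiplication by $\mathfrak a^l$ defines its leading term in the transversal directions. This is an element of
$$\operatorname{Hom}\big(\mathfrak a^l/\mathfrak a^{l+1},(M_1)_{\le k-l}\big),$$
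taken over the coordinate ring of $C/C^\flat$. The vector fields of $\mathfrak p'$ generate the normal bundle of this affine variety. Hence the same leading term is attained by a sum of sections $X_1\cdots X_lu$ with $X_i\in\mathfrak p'$ and $u\in(M_1)_{\le k-l}$. Subtracting it and using induction on $l$ proves (6.1).

Since $C$ is reductive, (6.1) gives $v|_{Y^\circ}=\tilde u+v_1$, where $v_1\in\mathfrak p'M^\circ_{\le k-1}$ is $C$-invariant. The symbol of $v_1$ vanishes on $\mu=0$.

By (E), for large $a$ the section $\Delta_1^av_1$ lies in $\mathfrak hM$ for the word $x[a]$. By Proposition 5.2,
$$|\Delta_1|^{2a}\Lambda_{v,v}=\Lambda_{\Delta_1^a\tilde u,\,\Delta_1^a\tilde u}.$$
So $v^\flat=u$ has the required properties. ∎

### 6.2. The formula for all words

**Theorem 6.2.** *If $x$ is not relevant, then $\Lambda_{v,v}=0$ for all $v\in M^C$. If $x$ is relevant and $v\in M^C_{\le m(x)}$, then*
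$$\Lambda_{v,v}(w)=(-1)^{m(x)}\,|v|_\Omega^2\;\mathcal Z(x).$$

*Proof.* We check the hypotheses of Lemma 3.1 for this statement.

In rank $0$ the variety $Y$ is a point, the word is relevant, and both sides are $|v|^2$.

Conditions (a) and (b) follow from Lemma 6.1 and Proposition 4.3, as $m(x)=m(x^\flat)$ and $|v|_\Omega=|v^\flat|_{\Omega^\flat}$.

If $x$ is deletable with $\epsilon_1=-\eta$, it is not relevant and $Z$ lies in the $H$-stable divisor $\Delta_1=0$. Then $\Lambda_{v,v}$ is supported there, and it vanishes by Lemma 4.2.

Invariance under (S1) and (S2) is clear. It remains to treat (S3).

In type F, $M$ is the tensor product of a module for the two flag varieties with the polynomials in the coordinates of $\zeta$ of sign $\eta$ and the derivatives $\partial_\zeta$ of sign $-\eta$. The substitution $\zeta\mapsto\partial_z$, $\partial_\zeta\mapsto-z$ defines a $C$-equivariant isomorphism $v\mapsto\hat v$ onto the module of the transformed word.

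Let a monomial have degree $a$ in $\zeta$ and degree $b$ in $\partial_\zeta$. The centre of $H$ acts on the flag factor by a character. So invariance under the centre forces $a-b$ to have a fixed value $k$. The monomial contributes $b$ to the order of $v$ and $a$ to the order of $\hat v$. Hence $v\mapsto\hat v$ raises the order of $C$-invariant sections by $k$, and it matches their symbols.

Likewise an invariant section on $\Omega$ has degree $k$ under $(\zeta,z)\mapsto(t\zeta,t^{-1}z)$. Its degree in $(\zeta,N,N')$ therefore exceeds its degree in $(z,N,N')$ by $k$. So $m(x)$ also increases by $k$, and $|\hat v|_\Omega=|v|_\Omega$.

Finally, the Fourier transform interchanges $1$ and $\delta$. On the antiholomorphic variables it acts by $\bar\zeta\mapsto-\bar\partial_z$ and $\bar\partial_\zeta\mapsto\bar z$. It therefore carries $S(v,v)$ to $(-1)^kS(\hat v,\hat v)$. Since it commutes with $H$ and fixes $w$, the statement is invariant under (S3). ∎

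*Proof of Theorem A.* The form $I$ factors through the projection onto $\Pi^{K'}$, which preserves the filtration of $M$. If the pair is not relevant, Theorem 6.2, (5.1) and polarization give $I=0$ on $M$. The same holds on the smooth vectors by continuity.

Let the pair be relevant. By Lemma 3.2, $\Omega$ is one orbit of $C=K'_{\mathbf C}$. By Lemma 2.1, $\Phi$ is an invariant section of degree $m$, and it does not vanish on $\Omega$. So $m(x)=m$, and $P/\Phi$ is constant on $\Omega$.

The vector $v_P$ lies in $M^C_{\le m}$, has symbol $\pm P$, and satisfies $\theta v_P=(-1)^mv_P$. At an integral point of $\Omega$ every $\Delta_c^\pm$ is a unit, so $|v_\Phi|_\Omega=1$ and $|v_P|_\Omega=|a|$. Theorem 6.2 and (5.1) give
$$I(v_P,v_P)=(p-1)!\,b_{n-1}^2\,|a|^2\,\frac{\mathcal L(\lambda,\nu)}{b_{n-1}} .$$
This proves (i) and (iii). The vectors in (ii) lie in $M_{\le m-1}$, where the symbol of order $m$ is zero. ∎

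## 7. The minimal $K$-types

### 7.1. Proof of Theorem B

If $I$ is non-zero on $\tau\otimes\tau'^\vee$, then the pair is relevant and this space has a $K'$-invariant vector, so $\tau'\subset\tau$.

Conversely, suppose that the pair is relevant and $\tau'\subset\tau$. Let $g_c^\epsilon>0$. By (2.1), the letters of sign $\epsilon$ among the first $c$ are exactly those of that sign for which $\kappa_t$ exceeds a certain bound. By the branching law, the excess of kind $\lambda$ among them is $0$ if $\epsilon=-$, and is $0$ or $1$ if $\epsilon=+$. So $\Delta_c^\epsilon$ does not involve $N$. Hence $m=0$, and $v_\Phi=\Phi$ spans the line $(\tau\otimes\tau'^\vee)^{K'}$.

Write $\Phi=\Phi^+\Phi^-$ and $\tau'=\tau'^+\boxtimes\tau'^-$. The factor $\Phi^+$ is the monomial in the $f_c$ of section 4.1 for $GL_p\times GL_{p-1}$, with the parameters $\lambda^K,\nu^K$. By Lemma 4.1,
$$\|\Phi^+\|^2=b_p\,\mathcal L(\lambda^K,\nu^K).$$
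The factor $\Phi^-$ is a product of principal minors. It is the matrix coefficient of $\tau'^-$ between unit highest weight vectors, so $\|\Phi^-\|^2=1/\dim\tau'^-$.

The projection of $f\otimes\bar u$ onto the invariant line has squared norm $|\langle f,\iota u\rangle|^2/\dim\tau'$. By Theorem A,
$$C_\infty=\frac{I(\Phi,\Phi)}{\|\Phi\|^2\dim\tau'}=\frac{(p-1)!\,b_{n-1}\,\mathcal L(\lambda,\nu)}{b_p\,\dim\tau'^+\;\mathcal L(\lambda^K,\nu^K)} .$$
Now use $b_p=(p-1)!\,b_{p-1}$ and Weyl's formula $\dim\tau'^+=\prod_{j<l}(\nu_j^K-\nu_l^K)/b_{p-1}$. ∎

### 7.2. The product formula

Let $\pi$ and $\sigma$ be discrete series forming a relevant pair with $m=0$. If $h_c\notin\{0,1\}$, then $\Delta_c^-$ has positive degree, so $g_c^-=0$. This means that $x_c$ and $x_{c+1}$ both have sign $-$ and differ by $\frac12$.

Consequently the letters of sign $+$ form a sequence $y_1>\dots>y_{2p-1}$, with $y_a$ of kind $\lambda$ exactly for odd $a$. The letters of sign $-$ form $q$ adjacent pairs $(z_k,z_k')$, with $z_k$ of kind $\lambda$ and $z_k'=z_k\pm\frac12$.

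Let $d_{ab}$ be the number of these pairs between $y_a$ and $y_b$. By (2.1) the corresponding entries of $\lambda^K,\nu^K$ differ by $y_a-y_b+d_{ab}$. Put $\delta_a=1$ for odd $a$ and $\delta_a=0$ for even $a$.

The formal degree of $\sigma$ is $d(\sigma)=\prod_{j<l}(\nu_j-\nu_l)/b_{n-1}$. Cancelling Gamma factors in Theorem B gives $C_\infty=1/(d(\sigma)s)$, where
$$s=\prod_{a<b}\Big(y_a-y_b+\frac{\delta_a+\delta_b}2\Big)_{d_{ab}}^{(-1)^{a+b+1}}\cdot\frac{\prod'_{a\text{ odd},\,k}|y_a-z_k|}{\prod'_{a\text{ even},\,k}|y_a-z_k'|}\cdot\prod_{z_k>z_k'>z_l'>z_l}\frac{z_k-z_l}{z_k-z_l-1}.$$
Here $(\cdot)_d$ is the rising factorial, and $\prod'$ runs over those $(a,k)$ for which $z_k'$ lies between $y_a$ and $z_k$.

In the case of [J] we have $q=1$, $\lambda=(A_1,\dots,A_n)$, $z_1=A_{k+1}$ and $z_1'=A_{k+1}+\frac12$. The other entries of $\nu$ are the $A_i-\frac12$ with $i\ne k+1,n$. The first product reduces to $\prod_{i\le k}(A_i-A_n)/(A_i-A_n+1)$, and the last is empty. So
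$$s=\prod_{i=1}^k\frac{(A_i-A_{k+1})(A_i-A_n)}{(A_i-A_{k+1}-1)(A_i-A_n+1)},$$
which is the constant of [J, Theorem A].
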